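\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\title[Convolution operators without hyperinvariant subspaces]{Random shifts,
convolution operators and transitive graphs without hyperinvariant subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\Tree}{\mathcal{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\begin{abstract}
We show that the hyperinvariant subspace problem has a negative answer for a
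convolution operator with five--point support on a solvable group, and for the
adjacency operator of a vertex--transitive directed graph of finite degree.
Both examples come from a converse to the Haagerup--Schultz theorem: the
weighted shift with bounded, positive, independent and identically distributed
weights has a nontrivial hyperinvariant subspace if and only if the logarithm
of a weight is integrable.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{Overview}
A closed subspace is \emph{hyperinvariant} for a Hilbert space operator $x$ if
it is invariant under all bounded operators commuting with $x$. The triangular
operator $T$ of Dykema and Haagerup \cite{DHa}, the limit of upper triangular
Gaussian random matrices, was proposed as an operator which might have no
nontrivial subspace of this kind. \'Sniady \cite{Sniady} established the
conjectured formula
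\begin{equation}
\label{eq:sniady}
\phi\big[\big(T^k(T^*)^k\big)^n\big]=\frac{n^{nk}}{(nk+1)!}
\end{equation}
for its moments, and with the help of his results it was shown that $T$ does
have nontrivial hyperinvariant subspaces \cite{DHb}. Operators without them
were found only in 2026 \cite{OpenAIa,OpenAIb}, as weighted shifts with weights
designed for this purpose. We show that such operators also occur among the
natural objects of the theory: limits of triangular random matrices with
independent entries, elements of group algebras, and adjacency operators.

Let $\nu\neq\delta_0$ be a compactly supported probability measure on
$[0,\infty)$, and let $S_\nu$ be the limit in $*$--moments of the random
matrices
\begin{equation}
\label{eq:matrix}
\begin{bmatrix}
0&\omega_1&&\\
&0&\ddots&\\
&&\ddots&\omega_{N-1}\\
&&&0
\end{bmatrix},
\end{equation}
where $\omega_1,\omega_2,\dots$ are independent with law $\nu$. Our main
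result, Theorem \ref{theo:main}, says that $S_\nu$ has no nontrivial
hyperinvariant subspace if and only if
\begin{equation}
\label{eq:condition}
\nu(\{0\})=0\qquad\text{and}\qquad\int\log t\dd\nu(t)=-\infty .
\end{equation}
In other words, there is no such subspace unless one is supplied by the kernel
or by the theorem of Haagerup and Schultz \cite{HS}.

Since \eqref{eq:condition} requires no regularity of $\nu$, it can be verified
for measures which come from algebra. Let $s$ and $t$ be the lamp and the shift
which generate the lamplighter group $C_2\wr\Z$, and let $u$ be the outer shift
in the solvable group $G=(C_2\wr\Z)\wr\Z$. We prove (Theorem \ref{theo:group})
that for $0<\theta<1$ the operator of convolution on $\ell^2(G)$ by
\begin{equation}
\label{eq:element}
x_\theta=u\,\big(t+ts+t^{-1}+st^{-1}+4\cos\pi\theta\big)
\end{equation}
has no nontrivial hyperinvariant subspace exactly when
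\begin{equation}
\label{eq:liouville}
\theta\notin\Q\qquad\text{and}\qquad
\sum_{q\geq2}2^{-q}\log|\sin\pi q\theta|=-\infty .
\end{equation}
On a sofic group every such example must have a transcendental coefficient
(Theorem \ref{theo:rings}). Nevertheless, we construct a vertex--transitive
directed graph of finite degree whose adjacency operator, a matrix of zeros and
ones, has no nontrivial hyperinvariant subspace (Theorem \ref{theo:graph}). All
these counterexamples generate the hyperfinite $II_1$ factor.

The rest of Sect.\ \ref{sec:intro} describes earlier work. Sect.\
\ref{sec:prelim} collects the facts about von Neumann algebras which we need.
The criterion \eqref{eq:condition} is proved in Sect.\ \ref{sec:main} and
applied to groups and graphs in Sect.\ \ref{sec:applications}. The proofs of
three lemmas are deferred to Sect.\ \ref{sec:technical}.

\subsection{Hyperinvariant subspaces---motivations}
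Haagerup and Schultz \cite{HS} proved that an element of a $II_1$ factor has a
nontrivial hyperinvariant subspace whenever its Brown measure is not a point
mass. The remaining case was studied on examples, among them operator--valued
circular elements \cite{DHb,Dykema} and weighted shifts over measure preserving
transformations \cite{DS,ZFS}. The operator $S_\nu$ belongs to the second
class, the transformation being a Bernoulli shift.

The first counterexamples are due to OpenAI. The paper \cite{OpenAIa} gives a
quasinilpotent weighted irrational rotation with no nontrivial invariant
projection in the hyperfinite $II_1$ factor. The paper \cite{OpenAIb},
simplified by M\"uller and Tomilov \cite{MT}, gives a direct integral of
weighted shifts over an odometer. There the weights are so regular that Domar's
theorem \cite{Domar} lists all invariant subspaces of each fibre, and a
commuting operator which passes from one fibre to another rules them out. The
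ordinary invariant subspace problem has since been answered in the negative as
well; see \cite{Badea} and the references there. To our knowledge, no
counterexample was known among finitely supported convolution operators or
adjacency operators of transitive graphs.

We share with \cite{OpenAIb} the use of a direct integral and of commuting
operators which connect different fibres. Independent weights are too irregular
for Domar's theorem, however, and we do not classify the invariant subspaces of
any fibre. Instead we exchange an exceptionally small weight with an ordinary
one. The operator which intertwines the two fibres is then almost a projection
onto a finite interval, and the problem reduces to an inequality for the
product of two polynomials.

Two questions are not settled here. We do not decide whether our operators have
nontrivial invariant projections in the factors they generate; in this respect
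the conclusion of \cite{OpenAIa} is stronger than ours. We also do not decide
whether a counterexample exists in an integral group ring. Theorem
\ref{theo:rings} reduces the latter question to one about determinants.

\section{Operators in finite von Neumann algebras}
\label{sec:prelim}

All Hilbert spaces are separable and all groups are countable. We denote by
$\A$ a von Neumann algebra with a faithful normal tracial state $\phi$.

\subsection{Amplification}
For an operator $x$ on $\Ha$ we write $x^{(\infty)}=x\otimes1$, acting on
$\Ha\otimes\ell^2$. We shall use the standard fact that any two faithful normal
unital representations of a von Neumann algebra on separable spaces have
unitarily equivalent infinite amplifications. The next lemma is well known,
cf.\ \cite{Dykema}.

\begin{lemma}
\label{lem:amplification}
An operator $x$ has a nontrivial hyperinvariant subspace if and only if
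$x^{(\infty)}$ has one. For $x\in\A$ this property depends only on the
$*$--moments of $x$.
\end{lemma}
\begin{proof}
A hyperinvariant projection of $x^{(\infty)}$ commutes with
$1\otimes B(\ell^2)$, so it has the form $P\otimes1$. The commutant of
$x^{(\infty)}$ consists of the bounded matrices whose entries commute with $x$.
Hence $P\otimes1$ is hyperinvariant for $x^{(\infty)}$ exactly when $P$ is
hyperinvariant for $x$. If $x$ and $y$ have the same $*$--moments, then
$x\mapsto y$ extends to an isomorphism of the generated von Neumann algebras,
so $x^{(\infty)}$ and $y^{(\infty)}$ are unitarily equivalent.
\end{proof}

\subsection{Determinant and Brown measure}
For $x\in\A$ let $\nu_x$ be the distribution of $|x|$ with respect to $\phi$.
The operator $x$ is injective if and only if $\nu_x(\{0\})=0$. Its
Fuglede--Kadison determinant is
$$\Delta(x)=\exp\int\log t\dd\nu_x(t)\in[0,\infty).$$
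The Brown measure \cite{Brown} of $x$ is a probability measure $\beta_x$ on
$\C$ which has mean $\phi(x)$ and satisfies
$\log\Delta(x-z)=\int\log|w-z|\dd\beta_x(w)$ for all $z\in\C$.

\begin{proposition}
\label{prop:necessary}
If $x\in\A$ is not a scalar and has no nontrivial hyperinvariant subspace, then
$x-\phi(x)$ is injective and $\Delta\big(x-\phi(x)\big)=0$.
\end{proposition}
\begin{proof}
The kernel of $x-\phi(x)$ is hyperinvariant, so it is zero. The algebra $\A$
has a trace preserving embedding into a $II_1$ factor, so by Lemma
\ref{lem:amplification} we may apply the theorem of Haagerup and Schultz quoted
in Sect.\ \ref{sec:intro}. Thus $\beta_x$ is a point mass. It must be
$\delta_{\phi(x)}$, and this gives the second claim.
\end{proof}

\section{The main result}
\label{sec:main}

\subsection{Random weighted shift $S_\nu$}
Let $(\Omega,\Pp)=([0,\infty),\nu)^{\Z}$ and let $(e_k)$ be the standard basis
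of $\ell^2(\Z)$. For $\omega\in\Omega$ we put
$$S_\omega e_k=\omega_k e_{k+1},$$
and we define $S_\nu$ on $L^2\big(\Omega;\ell^2(\Z)\big)$ by
$(S_\nu\xi)(\omega)=S_\omega\xi(\omega)$.

We have $S_\nu=UD$, where $Ue_k=e_{k+1}$ and $D_\omega e_k=\omega_ke_k$. The
operators $U$ and $D$ generate the crossed product $L^\infty(\Omega)\rtimes\Z$,
with the trace $\phi(a)=\E\langle a_\omega e_0,e_0\rangle$. Clearly
$\phi(S_\nu)=0$, and $|S_\nu|=D$ has distribution $\nu$. The $*$--moments of
$S_\nu$ are the limits of the expected normalized $*$--moments of the matrices
\eqref{eq:matrix}. If \eqref{eq:condition} holds, then $UD$ is the polar
decomposition and the Bernoulli shift is nontrivial, so $S_\nu$ generates the
hyperfinite $II_1$ factor.

\begin{theorem}
\label{theo:main}
Let $\nu\neq\delta_0$ be a compactly supported probability measure on
$[0,\infty)$. The operator $S_\nu$ has no nontrivial hyperinvariant subspace if
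and only if $\nu$ satisfies \eqref{eq:condition}.
\end{theorem}

\begin{example}
The weights $\omega_k=\exp(-r_k^{-\alpha})$, where $\alpha>0$ and the $r_k$ are
independent and uniform on $(0,1)$, give an operator without nontrivial
hyperinvariant subspaces exactly when $\alpha\geq1$.
\end{example}

Condition \eqref{eq:condition} is necessary by Proposition
\ref{prop:necessary}. For the proof of sufficiency we assume
\eqref{eq:condition} and rescale $S_\nu$, so that $\Omega=(0,1]^{\Z}$. We write
$$\ell_k=-\log\omega_k,\qquad \sigma_n=\sum_{|k|<n}\ell_k,\qquad
I_n=\{-n+1,\dots,n\}.$$
The variables $\ell_k$ are independent, identically distributed, finite and
nonnegative, and $\E\ell_k=\infty$.

\subsection{Exchange of two weights}
Let $\rho:\Omega\to\Omega$ be the shift, $(\rho\omega)_k=\omega_{k+1}$. For
$n\geq1$ let $\tau_n:\Omega\to\Omega$ exchange the coordinates $\omega_{-n}$
and $\omega_n$. All these maps preserve $\Pp$. We define a diagonal operator
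$K_{n,\omega}$ by
$$K_{n,\omega}e_k=\begin{cases}e_k&\text{for }k\in I_n,\\
(\omega_{-n}/\omega_n)\,e_k&\text{for }k\notin I_n.\end{cases}$$
Then
\begin{equation}
\label{eq:intertwine}
S_{\rho\omega}U^{-1}=U^{-1}S_\omega,\qquad
S_{\tau_n\omega}K_{n,\omega}=K_{n,\omega}S_\omega .
\end{equation}
In the second identity only the vectors $e_{-n}$ and $e_n$ need attention. Both
sides send them to $\omega_{-n}e_{-n+1}$ and $\omega_{-n}e_{n+1}$,
respectively.

\begin{proposition}
\label{prop:field}
The projection $P$ onto a hyperinvariant subspace of $S_\nu$ is given by a
measurable field $(P_\omega)$ of projections on $\ell^2(\Z)$. For almost every
$\omega$ we have
\begin{equation}
\label{eq:stationary}
P_{\rho\omega}=U^{-1}P_\omega U
\end{equation}
and, for all $d\geq0$ and all $n\geq1$ such that $\omega_{-n}\leq\omega_n$,
\begin{equation}
\label{eq:orthogonal}
(1-P_{\tau_n\omega})\,S_{\tau_n\omega}^d\,K_{n,\omega}\,P_\omega=0 .
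\end{equation}
\end{proposition}
\begin{proof}
The multiplications by functions from $L^\infty(\Omega)$ form a $*$--algebra
commuting with $S_\nu$. They therefore commute with $P$, which means that $P$
is decomposable. By \eqref{eq:intertwine}, the operators $V$ and $V_n$ given by
$$(V\xi)(\rho\omega)=U^{-1}\xi(\omega),\qquad
(V_n\xi)(\tau_n\omega)=\mathbf{1}_{\{\omega_{-n}\leq\omega_n\}}
K_{n,\omega}\xi(\omega)$$
commute with $S_\nu$. The operator $V$ is unitary and $V^{-1}$ also commutes
with $S_\nu$, so $VP=PV$; this is \eqref{eq:stationary}. The operator $V_n$ is
a contraction, and the relation $(1-P)S_\nu^dV_nP=0$ is \eqref{eq:orthogonal}.
\end{proof}

\subsection{Proof of the criterion}
The proof rests on the following two lemmas, which are established in Sect.\
\ref{sec:technical}. The first is a quantitative form of the fact that orders
of vanishing add up when polynomials are multiplied. It is essential that the
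loss is only exponential in $n$.

\begin{lemma}
\label{lem:polynomials}
Let $n\geq1$ and $\gamma>0$. Let $A(z)=\sum A_iz^i$ and $B(z)=\sum B_jz^j$ be
polynomials of degree less than $2n$ whose coefficients have modulus at most
$1$. Suppose that $|A_i|\geq\gamma$ and $|B_j|\geq\gamma$ for some $i,j$ with
$i+j\leq n$. Then one of the coefficients of $1,z,\dots,z^{2n-1}$ in $AB$ has
modulus at least $\gamma^4e^{-10n}$.
\end{lemma}

We call an integer $n\geq1$ \emph{dominant} for $\omega$ if
$$|\ell_n-\ell_{-n}|>11\,(n+\sigma_n).$$

\begin{lemma}
\label{lem:dominant}
Almost surely there are infinitely many dominant integers.
\end{lemma}

We begin with a deterministic consequence of Lemma \ref{lem:polynomials}.

\begin{proposition}
\label{prop:window}
Let $\omega\in\Omega$ and $n\geq1$ be such that
$\varepsilon=\omega_{-n}/\omega_n\leq1$. Let $\xi,\eta\in\ell^2(\Z)$ have norm
at most $1$ and satisfy
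\begin{equation}
\label{eq:window}
\langle S_{\tau_n\omega}^dK_{n,\omega}\xi,\eta\rangle=0
\qquad\text{for all }d\geq0 .
\end{equation}
If $c>0$ and $|\xi_a|\geq c$, $|\eta_b|\geq c$ for some $a,b\in I_n$ with
$b-a\geq n$, then
$$\varepsilon\geq c^4e^{-4\sigma_n-10n}.$$
\end{proposition}
\begin{proof}
For $k\in I_n$ put $w_k=\omega_{-n+1}\cdots\omega_{k-1}$, so that
$e^{-\sigma_n}\leq w_k\leq1$. The operator $S_{\tau_n\omega}^dK_{n,\omega}$
sends $e_k$ to a positive multiple of $e_{k+d}$. If both $k$ and $k+d$ lie in
$I_n$, the factor is $w_{k+d}/w_k$. In all other cases it is at most
$\varepsilon$. For $k\notin I_n$ this is due to $K_{n,\omega}$. For $k\in I_n$
and $k+d>n$ the factor contains the weight
$(\tau_n\omega)_n=\omega_{-n}\leq\varepsilon$. Hence \eqref{eq:window} and the
Cauchy--Schwarz inequality give
\begin{equation}
\label{eq:small}
\bigg|\sum_{k:\ k,\,k+d\in I_n}\frac{w_{k+d}}{w_k}\,
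\xi_k\,\overline{\eta_{k+d}}\bigg|\leq\varepsilon\qquad\text{for all }d\geq0 .
\end{equation}

Consider the polynomials
$$A(z)=e^{-\sigma_n}\sum_{k\in I_n}\frac{\xi_k}{w_k}\,z^{k+n-1},\qquad
B(z)=\sum_{k\in I_n}w_k\,\overline{\eta_k}\,z^{n-k}.$$
They have degree less than $2n$ and coefficients of modulus at most $1$. For
$0\leq d<2n$ the coefficient of $z^{2n-1-d}$ in $AB$ is $e^{-\sigma_n}$ times
the sum in \eqref{eq:small}, so its modulus is at most $\varepsilon$. For
$i=a+n-1$ and $j=n-b$ we have $|A_i|,|B_j|\geq ce^{-\sigma_n}$ and
$i+j=2n-1-(b-a)<n$. It remains to apply Lemma \ref{lem:polynomials} with
$\gamma=ce^{-\sigma_n}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Suppose that $P\neq0,1$ is the projection onto a hyperinvariant subspace. By
\eqref{eq:stationary},
$$\|P_\omega e_k\|=\|P_{\rho^k\omega}e_0\|,\qquad
\|(1-P_\omega)e_k\|=\|(1-P_{\rho^k\omega})e_0\|.$$
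So there is $c\in(0,1)$ such that each of the events $\|P_\omega e_0\|^2\geq c$
and $\|(1-P_\omega)e_0\|^2\geq c$ has positive probability. By the ergodic
theorem, for almost every $\omega$ and all sufficiently large $n$,
\begin{equation}
\label{eq:good}
\begin{aligned}
\|P_\omega e_a\|^2&\geq c&&\text{for some $a$ with }-n<a\leq-n/2,\\
\|(1-P_\omega)e_b\|^2&\geq c&&\text{for some $b$ with }n/2\leq b\leq n .
\end{aligned}
\end{equation}
We can therefore fix an integer $n_0\geq4\log(1/c)$ and a set $\Omega_0$ with
$\Pp(\Omega_0)>1/2$ on which \eqref{eq:orthogonal} holds and \eqref{eq:good}
holds for all $n\geq n_0$.

Let $n(\omega)$ be the least dominant integer which is at least $n_0$. It is
finite almost surely by Lemma \ref{lem:dominant}. For $m<n$ the dominance of
$m$ does not involve $\omega_{-n}$ or $\omega_n$, and the dominance of $n$ is
symmetric in these two coordinates. Thus $\tau_n$ maps the event
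$\{n(\omega)=n\}$ onto itself. It follows that
$$\omega\mapsto\omega'=\tau_{n(\omega)}\omega$$
is a measure preserving involution. Since $\Pp(\Omega_0)>1/2$, there is
$\omega$ such that both $\omega$ and $\omega'$ belong to $\Omega_0$. Put
$n=n(\omega)=n(\omega')$. After interchanging $\omega$ and $\omega'$ if
necessary, we have $\omega_{-n}\leq\omega_n$.

Take $a$ from \eqref{eq:good} for $\omega$ and $b$ from \eqref{eq:good} for
$\omega'$, and put
$$\xi=P_\omega e_a,\qquad\eta=(1-P_{\omega'})e_b .$$
Then $\xi_a\geq c$, $\eta_b\geq c$ and $b-a\geq n$, while \eqref{eq:window}
follows from \eqref{eq:orthogonal}. Proposition \ref{prop:window} gives
$$\ell_{-n}-\ell_n\leq4\sigma_n+10n+4\log(1/c)\leq11\,(n+\sigma_n),$$
which contradicts the dominance of $n$.
\end{proof}

Together with Proposition \ref{prop:necessary}, the theorem determines the
singular value distributions of all counterexamples in $II_1$ factors.

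\begin{corollary}
A compactly supported probability measure $\nu$ on $[0,\infty)$ is the
distribution of $|x|$ for some nonzero trace--zero element $x$ of a $II_1$
factor with no nontrivial hyperinvariant subspace if and only if $\nu$
satisfies \eqref{eq:condition}.
\end{corollary}

\begin{remark}
The triangular operator $T$ is injective and quasinilpotent \cite{DHa}, so
$\nu=\nu_T$ satisfies \eqref{eq:condition}. For this measure $S_\nu$ obeys
\eqref{eq:sniady} with $k=1$ and, unlike $T$, has no nontrivial hyperinvariant
subspace.
\end{remark}

\section{Convolution operators and adjacency operators}
\label{sec:applications}

\subsection{Lamplighter operators}
Let $X$ be a countable set with a base point $o$. We call a bounded
self--adjoint operator $Y$ on $\ell^2(X)$ \emph{homogeneous} if its spectral
measure at the vector $\delta_x$ is the same for all $x\in X$. We denote this
measure by $\mu_Y$. Let $\widetilde X$ be the set of functions $\Z\to X$ equal
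to $o$ outside a finite set, and let $Y_k$ be the operator on
$\ell^2(\widetilde X)$ which acts as $Y$ on the $k$--th coordinate. We define
$L_Y$ on $\ell^2(\widetilde X\times\Z)=\ell^2(\widetilde X)\otimes\ell^2(\Z)$
by
$$L_Y(\xi\otimes e_k)=Y_k\xi\otimes e_{k+1}.$$
The next proof uses the familiar correspondence between wreath products and
random operators, cf.\ \cite{LNW}.

\begin{proposition}
\label{prop:lamplighter}
Let $Y\neq0$ be homogeneous. The operator $L_Y$ has no nontrivial
hyperinvariant subspace if and only if
\begin{equation}
\label{eq:conditionY}
\mu_Y(\{0\})=0\qquad\text{and}\qquad\int\log|t|\dd\mu_Y(t)=-\infty .
\end{equation}
\end{proposition}
\begin{proof}
The operators $Y_k$ commute. Let $J_k=\operatorname{sgn}Y_k$, with the
convention $\operatorname{sgn}0=1$, and define unitaries $W_k$, $k\in\Z$, by
$W_0=1$ and $W_{k+1}=J_kW_k$. Conjugation of $L_Y$ by $\bigoplus_kW_k$ replaces
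each $Y_k$ by $|Y_k|$.

Let $\nu$ be the image of $\mu_Y$ under $t\mapsto|t|$. The joint spectral
measure of the family $(|Y_k|)$ at every basis vector of $\ell^2(\widetilde X)$
is $\nu^{\Z}$. Hence $\omega_k\mapsto|Y_k|$ extends to a faithful normal
representation of $L^\infty(\Omega,\nu^\Z)$. After infinite amplification it is
unitarily equivalent to the amplified representation by multiplication on
$L^2(\Omega)$. So $L_Y^{(\infty)}$ is unitarily equivalent to
$S_\nu^{(\infty)}$, and we conclude by Lemma \ref{lem:amplification} and
Theorem \ref{theo:main}.
\end{proof}

\subsection{Group algebras}
An element of $\C[\Gamma]$ acts on $\ell^2(\Gamma)$ by left convolution, and
its trace $\phi$ is the coefficient of the identity. Every self--adjoint
$y\in\C[\Gamma]$ is homogeneous, since it commutes with right translations.

The wreath product $\Gamma\wr\Z$ consists of the products $u^kf$ with $k\in\Z$
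and $f\in\widetilde\Gamma=\bigoplus_\Z\Gamma$. Here
$u^{-1}\gamma_ku=\gamma_{k+1}$, where $\gamma_k$ is the copy of
$\gamma\in\Gamma$ in the $k$--th summand. We identify $\gamma$ with $\gamma_0$.
Since $u\gamma\cdot u^kf=u^{k+1}\gamma_kf$, \emph{the operator $L_y$ is the
convolution by $uy\in\C[\Gamma\wr\Z]$.}

\begin{theorem}
\label{theo:group}
Let $G=(C_2\wr\Z)\wr\Z$ and $0<\theta<1$. The convolution operator
\eqref{eq:element} on $\ell^2(G)$ has no nontrivial hyperinvariant subspace if
and only if $\theta$ satisfies \eqref{eq:liouville}.
\end{theorem}
\begin{proof}
We have $x_\theta=L_y$, where $y=h+4\cos\pi\theta$ and
$$h=t(1+s)+(1+s)t^{-1}\in\C[C_2\wr\Z].$$
The spectral measure of $h$ is known \cite{GZ,DicksSchick}; we recall the
computation. The Fourier transform on $\bigoplus_\Z C_2$ turns $t(1+s)$ into
the random weighted shift whose weights are $0$ and $2$ with equal
probabilities. So $h/2$ becomes the adjacency operator of bond percolation on
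$\Z$ with parameter $1/2$. A given interval of $q-1$ vertices is a cluster with
probability $2^{-q}$, and its adjacency eigenvalues are $2\cos(\pi j/q)$ for
$1\leq j<q$. Summing over the intervals which contain $0$ we get
$$\mu_h=\sum_{q\geq2}2^{-q}\sum_{j=1}^{q-1}\delta_{4\cos(\pi j/q)} .$$
Thus $\mu_y(\{0\})=0$ if and only if $\theta$ is irrational. The Chebyshev
identity
$$\prod_{j=1}^{q-1}\Big(4\cos\pi\theta+4\cos\frac{\pi j}{q}\Big)
=2^{q-1}\,\frac{\sin\pi q\theta}{\sin\pi\theta}$$
shows that $\int\log|t|\dd\mu_y(t)$ differs from the series in
\eqref{eq:liouville} by a finite number. Now we apply Proposition
\ref{prop:lamplighter}.
\end{proof}

The existence of injective elements of determinant zero in complex group
algebras of wreath products is not new: see \cite{WWY}, where such elements are
obtained from continued fractions.

\begin{example}
Let $q_1=4$, $q_{j+1}=2^{2^{q_j}}$ and $\theta=\sum_j1/q_j$. This number is
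irrational and $|\sin\pi q_j\theta|\leq2\pi q_j/q_{j+1}$. The term $q=q_j$ of
the series in \eqref{eq:liouville} is therefore at most $-\log2+o(1)$, and all
terms are nonpositive, so \eqref{eq:liouville} holds. As $\theta<1/2$, all five
coefficients of $x_\theta$ are positive. Hence \emph{the transition operator of
a random walk with five possible steps on a finitely generated solvable group
can have no nontrivial hyperinvariant subspace.}
\end{example}

\begin{remark}
By Lemma \ref{lem:amplification}, Theorem \ref{theo:group} remains true on
$\ell^2(G')$ for every group $G'$ containing $G$. By Higman's embedding theorem
$G'$ can be chosen finitely presented.
\end{remark}

More generally, the hyperinvariant subspace problem for group rings is
equivalent to a question about determinants.

\begin{theorem}
\label{theo:rings}
Let $\Gamma$ be a group and let $R\subseteq\C$ be a unital subring closed under
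complex conjugation.
\begin{enumerate}
\item If some injective element of $R[\Gamma]$ has determinant zero, then
$R[\Gamma\wr\Z]$ contains a nonscalar element with no nontrivial hyperinvariant
subspace.
\item Otherwise every nonscalar element of $R[\Gamma]$ has a nontrivial
hyperinvariant subspace. This case occurs whenever $\Gamma$ is sofic and $R$
consists of algebraic numbers.
\end{enumerate}
\end{theorem}
\begin{proof}
If $y$ is injective and $\Delta(y)=0$, then $y^*y$ satisfies
\eqref{eq:conditionY}, and the element $uy^*y$ proves (1). The first assertion
of (2) follows from Proposition \ref{prop:necessary}, because $\phi(x)\in R$
for $x\in R[\Gamma]$.

The last assertion is a standard consequence of the determinant bound of Elek
and Szab\'o \cite{ES}. It implies that for sofic $\Gamma$ every square matrix
$a$ over $\Q[\Gamma]$ satisfies
\begin{equation}
\label{eq:class}
\int_{(0,\infty)}\log t\dd\nu_a(t)>-\infty .
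\end{equation}
Let $y$ have coefficients in a number field. Replace each coefficient by the
rational matrix of multiplication by it on this field. The resulting matrix $a$
is conjugate, by a constant matrix, to a diagonal matrix having $y$ as one of
its entries. Such a conjugation changes the generalized singular numbers by
bounded factors, so it preserves \eqref{eq:class}. Thus $y$ satisfies
\eqref{eq:class}, and $\Delta(y)>0$ if $y$ is injective.
\end{proof}

\begin{remark}
In particular, some integral group ring contains a counterexample if and only
if some integral group ring contains an injective element of determinant zero.
The counterexample \cite{OpenAIc} to the determinant conjecture has positive
determinant, so it does not decide this.
\end{remark}

\subsection{Transitive graphs}
We call a symmetric real matrix indexed by a countable set $X$
\emph{transitive} if each row has finitely many nonzero entries and the matrix
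is invariant under a transitive group of permutations of $X$. Such a matrix has
finitely many distinct entries and defines a bounded homogeneous operator. The
next lemma, proved in Sect.\ \ref{sec:technical}, shows that the arithmetic
obstruction \eqref{eq:class} disappears in this generality.

\begin{lemma}
\label{lem:machine}
There is a transitive matrix $Y$ with integer entries which satisfies
\eqref{eq:conditionY}.
\end{lemma}

\begin{theorem}
\label{theo:graph}
There is an infinite, weakly connected, vertex--transitive directed graph of
finite degree, without loops or multiple edges, whose adjacency operator has no
nontrivial hyperinvariant subspace.
\end{theorem}
\begin{proof}
We first replace the matrix $Y$ of Lemma \ref{lem:machine} by a matrix of zeros
and ones. Write $Y=\sum_{c\neq0}c\,Y^{(c)}$, where $Y^{(c)}$ is the indicator
matrix of the entries equal to $c$. Let $H=C_2^{\,r}$ have the basis
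$g_1,\dots,g_r$, and let $\chi_0$ be the character with $\chi_0(g_j)=-1$ for
all $j$. If $r$ is large, then for each nonzero entry $c$ we can choose a set
$H_c\subseteq H$ with $\sum_{g\in H_c}\chi_0(g)=c$. Let $z$ generate an
infinite cyclic group, and consider the matrix
$$Y'=\sum_{c\neq0}Y^{(c)}\otimes\sum_{g\in H_c}g
\;+\;1\otimes\sum_{j=1}^r(1+g_j)(z^j+z^{-j})$$
indexed by $X'=X\times H\times\langle z\rangle$. It is transitive, and its
entries are $0$ and $1$ because the summands have disjoint supports.

The Fourier transform on $H\times\langle z\rangle$ gives
$$\mu_{Y'}=2^{-r}\sum_{\chi\in\widehat H}\mu_\chi*\lambda_\chi .$$
Here $\mu_\chi$ is the spectral measure of
$\sum_c\big(\sum_{g\in H_c}\chi(g)\big)Y^{(c)}$, and $\lambda_\chi$ is the law
of $\sum_j2\big(1+\chi(g_j)\big)\cos j\alpha$ for a uniformly distributed angle
$\alpha$. For $\chi=\chi_0$ the convolution equals $\mu_Y$. For
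$\chi\neq\chi_0$ the trigonometric polynomial is not constant, so
$\lambda_\chi$ and $\mu_\chi*\lambda_\chi$ have no atoms. Since all these
measures have compact support, $Y'$ satisfies \eqref{eq:conditionY}.

By Proposition \ref{prop:lamplighter}, $L_{Y'}$ has no nontrivial
hyperinvariant subspace. It is the adjacency operator of the graph on
$\widetilde{X'}\times\Z$ which has an edge from $(f,k)$ to $(f',k+1)$ whenever
$f$ and $f'$ agree outside $\{k\}$ and $Y'\big(f(k),f'(k)\big)=1$. The
symmetries of $Y'$, applied to a single coordinate of $f$, and the simultaneous
translation of $f$ and $k$ generate a transitive group of automorphisms. So all
weak components of this graph are isomorphic, and by Lemma
\ref{lem:amplification} any one of them has the required properties.
\end{proof}

\section{Technical results}
\label{sec:technical}

It remains to prove Lemmas \ref{lem:polynomials}, \ref{lem:dominant} and
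\ref{lem:machine}. The first proof uses the Mahler measure, as in the classical
inequalities of Gelfond and Mahler for products of polynomials.

\begin{proof}[Proof of Lemma \ref{lem:polynomials}]
For $0<r\leq1$ and a nonzero polynomial $Q=\sum Q_iz^i$ put
$$M_r(Q)=\exp\frac1{2\pi}\int_0^{2\pi}\log|Q(re^{\mathrm{i}\alpha})|\dd\alpha .$$
This quantity is multiplicative in $Q$ and is at most $\sum_i|Q_i|r^i$.
Jensen's formula and Vieta's formulas give $|Q_i|r^i\leq2^{\deg Q}M_r(Q)$.

Let $\delta$ be the largest modulus of the coefficients of $1,\dots,z^{2n-1}$
in $AB$. The moduli of all coefficients of $AB$ sum to at most $4n^2$. Using
$2n\leq2^n$ we obtain
$$\gamma^2\,2^{-4n}r^n\leq M_r(A)M_r(B)=M_r(AB)\leq2^n\delta+2^{2n}r^{2n}.$$
We choose $r$ so that $r^n=\gamma^22^{-6n-1}$, which is allowed since
$\gamma\leq1$. Then the last term is half of the left--hand side. Therefore
$$\delta\geq\gamma^42^{-11n-2}\geq\gamma^42^{-13n}\geq\gamma^4e^{-10n}.\qedhere$$
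\end{proof}

Lemma \ref{lem:dominant} is a two--sided version of a theorem of Kesten
\cite{Kesten}: if nonnegative independent identically distributed variables
have infinite mean, then the ratio of a term to the sum of the preceding ones
is almost surely unbounded. We prove the version we need from L\'evy's
extension of the Borel--Cantelli lemma \cite[Corollary 2.3]{HH}. It states that
if $(\F_n)$ is a filtration and $Z_n\in[0,1]$ is $\F_{n+1}$--measurable, then
almost surely the series $\sum Z_n$ and $\sum\E(Z_n|\F_n)$ both converge or
both diverge.

\begin{proof}[Proof of Lemma \ref{lem:dominant}]
Let $\F_n$ be generated by the $\ell_k$ with $|k|<n$, and put
$$R_n=n+\sigma_n,\qquad X_n=R_{n+1}-R_n=1+\ell_n+\ell_{-n}.$$
The variable $R_n\geq1$ is $\F_n$--measurable, and $(\ell_n,\ell_{-n})$ is
independent of $\F_n$. Let
$$g(y)=\Pp(X_1>y),\qquad m(y)=\int_0^yg(x)\dd x=\E\min(X_1,y).$$
Then $yg(y)\leq m(y)$, and $m(y)\to\infty$ as $y\to\infty$ because
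$\E\ell_1=\infty$.

We claim that for each $C\geq1$,
\begin{equation}
\label{eq:diverge}
\sum_ng(CR_n)=\infty\qquad\text{almost surely.}
\end{equation}
The variables
$$\mathbf{1}_{\{X_n>CR_n\}}\qquad\text{and}\qquad
Z_n=\frac{g(CR_n)}{m(CR_n)}\min(X_n,CR_n)$$
take values in $[0,1]$, and both have conditional expectation $g(CR_n)$ given
$\F_n$. So almost surely on the event that the series \eqref{eq:diverge}
converges, we have $\sum Z_n<\infty$ and $X_n\leq CR_n$ for all large $n$. For
these $n$, since $g$ is nonincreasing,
$$\log\frac{m(CR_{n+1})}{m(CR_n)}
\leq\frac{m(CR_{n+1})-m(CR_n)}{m(CR_n)}
\leq\frac{CX_n\,g(CR_n)}{m(CR_n)}=CZ_n .$$
Thus the sequence $m(CR_n)$ is bounded on this event. This is impossible
because $R_n\geq n$, and \eqref{eq:diverge} follows.

Choose $M\geq0$ with $\Pp(\ell_1\leq M)\geq1/2$ and put $C=23+2M$. For $y\geq1$
we have $(Cy-1)/2\geq11y+M$, and hence
$$g(Cy)\leq2\,\Pp(\ell_1>11y+M)
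\leq4\,\Pp\big(|\ell_1-\ell_{-1}|>11y\big).$$
So the conditional probability that $n$ is dominant, given $\F_n$, is at least
$g(CR_n)/4$. Now \eqref{eq:diverge} and L\'evy's lemma finish the proof.
\end{proof}

The idea of encoding a computation in an invariant operator goes back to the
work of Austin \cite{Austin} and Grabowski \cite{Grabowski} on the Atiyah
problem. We run a counter machine on a product of trees. The spectral weight of
a computation is then bounded below in terms of its input alone, however long
the computation lasts.

\begin{proof}[Proof of Lemma \ref{lem:machine}]
Let $\N=\{0,1,2,\dots\}$. Consider the following moves on $\N^4$, where
$k,a,b\in\N$:
\begin{align*}
(0,k,a+1,b)&\to(0,k,a,b+4), & (0,k,0,b)&\to(1,k,0,b),\\
(1,k,a,b+1)&\to(1,k,a+1,b), & (1,k+1,a,0)&\to(0,k,a,0).
\end{align*}
The four rules have disjoint domains and disjoint ranges, so each state has at
most one successor and at most one predecessor. Every sequence of moves stops,
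because after finitely many moves it either stops or decreases the second
coordinate, which never increases. The state $z_k=(0,k,0,1)$ has no
predecessor. It leads to $(0,k-1,0,4)$, then to $(0,k-2,0,16)$, and so on, up
to $(0,0,0,4^k)$. After this at least $4^k$ further moves are made.

Let $V$ be the partial isometry on $\ell^2(\N^4)$ which sends $e_z$ to $e_{z'}$
if $z\to z'$, and to $0$ if $z$ has no successor. If $v$ denotes the unilateral
shift and $p=1-vv^*$, then
\begin{multline}
\label{eq:V}
V=p\otimes1\otimes v^*\otimes v^4+vp\otimes1\otimes p\otimes1\\
+vpv^*\otimes1\otimes v\otimes v^*+pv^*\otimes v^*\otimes1\otimes p .
\end{multline}
Put $F=1-2V^*$, and let $\mu_z$ be the spectral measure of $F^*F$ at $e_z$. It
is supported in $[0,9]$. If $F\xi=0$, then $\xi$ vanishes at the states without
a successor, and $\xi(z)=2\xi(z')$ whenever $z\to z'$. Hence $F$ is injective,
and no $\mu_z$ has an atom at $0$.

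Let $z_k=z^0\to z^1\to\dots\to z^n$ be the complete run starting at $z_k$, so
that $n\geq4^k$. The vector $\xi=\sum_{j=0}^n2^{-j}e_{z^j}$ satisfies
$\|\xi\|\leq2$ and $F\xi=2^{-n}e_{z^n}$. If $Q$ is the spectral projection of
$F^*F$ for the interval $[0,4^{1-n}]$, it follows that $\|(1-Q)\xi\|\leq1/2$.
Therefore
$$1=\langle\xi,e_{z_k}\rangle\leq\tfrac12+2\,\|Qe_{z_k}\| .$$
So $\mu_{z_k}\big([0,4^{1-n}]\big)\geq1/16$, which gives
\begin{equation}
\label{eq:deep}
\int\log\frac9t\dd\mu_{z_k}(t)\geq\frac{n}{16}\geq\frac{4^k}{16}.
\end{equation}

Now let $\Tree$ be the $5$--regular tree, oriented so that every vertex $x$ has
one parent $x^-$ and four children. The orientation preserving automorphisms
act transitively on $\Tree$. They commute with the isometry $\hat v$ of
$\ell^2(\Tree)$ given by $(\hat v\xi)(x)=\xi(x^-)/2$. Since
$\hat v^*\delta_x=\delta_{x^-}/2$, for every vertex $x$ and all $i,j\geq0$ we
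have
$$\langle\hat v^i\hat v^{*j}\delta_x,\delta_x\rangle
=\mathbf{1}_{\{i=j\}}\,4^{-i}
=\sum_{l\geq0}\tfrac34\,4^{-l}\langle v^iv^{*j}e_l,e_l\rangle .$$
Every word in an isometry and its adjoint reduces to one of this form, so the
two outer expressions agree for all words.

Define $\hat V$ on $\ell^2(\Tree^4)$ by substituting $\hat v$ for $v$ in
\eqref{eq:V}, and put $\hat F=1-2\hat V^*$. Then $\hat F^*\hat F$ is a
transitive matrix with rational entries. Applying the last formula in each of
the four tensor factors and comparing moments, we find that its spectral
measure is
$$\mu=\big(\tfrac34\big)^4\sum_{z\in\N^4}4^{-|z|}\mu_z ,$$
where $|z|$ is the sum of the coordinates of $z$. Thus $\mu(\{0\})=0$. Since
$|z_k|=k+1$, the estimate \eqref{eq:deep} gives
$$\int\log\frac9t\dd\mu(t)\geq
\big(\tfrac34\big)^4\sum_{k\geq0}4^{-k-1}\,\frac{4^k}{16}=\infty .$$
We take for $Y$ a positive integer multiple of $\hat F^*\hat F$ which clears
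the denominators.
\end{proof}

\end{document}
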